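\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\usepackage{cleveref}

\numberwithin{equation}{section}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Q}[Thm]{Question}
\newtheorem{Notation}[Thm]{Notation}
\newtheorem{Prob}[Thm]{Problem}
\newtheorem{Rmk}[Thm]{Remark}

\begin{document}

\title{Secant complexes of lattices and equations of higher secant varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every projective variety of dimension at least seven and every large $q$, we show that the $q$-secant variety of a sufficiently ample embedding is not cut out by forms of degree $q+1$, even as a set. Thus property $N_{q+1,1}$ fails, which answers a question of Eisenbud in the negative. The proof contracts edges in Voronoi graphs of lattices.
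\end{abstract}

\keywords{Higher secant varieties, secant complexes, edge contractions, Voronoi graphs}
\subjclass[2020]{Primary:~14N07; Secondary:~13D02, 05E45, 11H31}
\maketitle
\tableofcontents

\section{Introduction}

A \emph{variety} in this paper is irreducible, reduced and projective over $\CC$. Let $L$ be a very ample line bundle on a variety $X$, and put $V=H^0(X,L)$. Then $X$ lies in the space $\PP^r$ of lines in $V^\ast$, whose coordinate ring is $S=\Sym V$.

\begin{Def}
For $q\geq1$ the \emph{$q$-secant variety} $\sigma_qX\subseteq\PP^r$ is the closure of the union of the linear spans of $q$ points of $X$. Its homogeneous ideal is $I(\sigma_qX)$, and $S(\sigma_qX)=S/I(\sigma_qX)$.
\end{Def}

No nonzero form of degree at most $q$ vanishes on $\sigma_qX$. One says that $S(\sigma_qX)$ satisfies \emph{property $N_{q+1,p}$} if
$$
\operatorname{Tor}_i^S(S(\sigma_qX),\CC)_{i+j}=0\quad\text{for all }i\leq p\text{ and }j\geq q+1.
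$$
In particular, $N_{q+1,1}$ means that $I(\sigma_qX)$ is generated in the least possible degree $q+1$. The following question is attributed to Eisenbud in the introduction of \cite{CLPS}; see \cite[Question 1.5]{BGL} and \cite[Problem 6.3]{ENP}.

\begin{Q}\label{Q:Eisenbud}
Let $X$ be a smooth variety and $q,p\geq1$. Does $S(\sigma_qX)$ satisfy property $N_{q+1,p}$ when $L$ is sufficiently ample?
\end{Q}

Our main theorem shows that the answer is negative for \emph{every} variety of dimension at least seven. The failure occurs at the first step and is visible on closed points.

\begin{Thm}\label{thm:main}
There is an absolute constant $q_0$ with the following property. Let $X$ be a variety with $\dim X\geq7$, let $H$ be a very ample line bundle on $X$, and let $q\geq q_0$. Let $m$ be the least integer with $\binom{m+7}{7}>8q$. If $L$ is very ample and $H^0(X,L\otimes H^{-m})\neq0$, then
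\begin{enumerate}
\item\label{Main1} the forms of degree at most $1.008\,q$ in $I(\sigma_qX)$ have a common zero outside $\sigma_qX$, and
\item\label{Main2} $S(\sigma_qX)$ does not satisfy property $N_{q+1,p}$ for any $p\geq1$.
\end{enumerate}
\end{Thm}

The hypothesis holds for every sufficiently ample $L$. For example, it holds for $L=H^d$ with $d\geq m$, and $m$ grows only like $q^{1/7}$.

One motivation is the series of affirmative answers to \Cref{Q:Eisenbud}. Ein, Niu and Park \cite{ENP} settled it for curves. Choi, Lacini, Park and Sheridan \cite[Theorem B]{CLPS} settled it for surfaces, and for $q\leq3$ in any dimension. Effective bounds for $q=2$ were recently given by Choi and Park \cite{CP} and by Lacini \cite{Lacini}. These works leave open the range $\dim X\geq3$, $q\geq4$.

It was known that \emph{determinantal} equations do not suffice. Buczy\'nska and Buczy\'nski \cite{BB} proved this for catalecticant minors, and Ga{\l}\k{a}zka \cite{Galazka} for minors arising from vector bundles. Their reason is that such minors vanish on the span of any finite scheme of length $q$, smoothable or not. That argument says nothing about other forms of degree $q+1$. For smooth $X$ and sufficiently ample $L$, Agostini and Park \cite{AP} proved that there are no other forms when $\dim X\leq2$ or $q\leq2$. The surface case rests on Haiman's work \cite{Haiman}, whose conjectured extensions to higher dimension are false by Ercan \cite{Ercan}. We therefore control all forms of degree $q+1$ without describing them.

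The other motivation is the work of Choe and Jung \cite{CJ} on \emph{secant complexes}, which builds on Sturmfels and Sullivant \cite{SS}. For the clique complex of a graph, the equations of degree $q+1$ of the $q$-secant complex are the independent sets of size $q+1$. No edge lies in such a set, and Choe and Jung exploit this by contracting edges. We degenerate all but one of the local coordinates of $X$ to an infinite graph on a lattice. Contracting an edge then forces a linear factor in the remaining coordinate, and we count these factors. The count is governed by the following numbers.

\begin{Def}\label{def:kappa}
Let $Q$ be a positive definite quadratic form on $\ZZ^b$.
\begin{enumerate}
\item A vector $v\neq0$ is \emph{relevant} if $Q(w)>Q(v)$ for all $w\in v+2\ZZ^b$ other than $\pm v$. The \emph{Voronoi graph} $G_Q$ has vertex set $\ZZ^b$, and $a,a'$ are adjacent if $a-a'$ is relevant.
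\item A nonzero, even, finitely supported function $P:\ZZ^b\to\RR_{\geq0}$ is \emph{admissible} for $Q$ if $P(0)\leq2$, $P(v)\leq1$ for relevant $v$, $P(v)=0$ for all other $v$, and
$$
\sum_vP(v)\cos\langle v,\theta\rangle\geq0\quad\text{for all }\theta\in\RR^b.
$$
Its \emph{mass} is $\sum_vP(v)$.
\end{enumerate}
For $n\geq2$ let $\kappa_n$ be the supremum of the masses of admissible functions on $\ZZ^{n-1}$, over all $Q$.
\end{Def}

\begin{Thm}\label{thm:kappa}
For all $n\geq2$ we have
$$
\kappa_n\geq2n\qquad\text{and}\qquad\kappa_n\geq\frac1{4n}\left(\frac2{\sqrt3}\right)^n.
$$
Moreover, $\ZZ^6$ carries an admissible function of mass $256/11$.
\end{Thm}

Two further results follow. The first says that the failure in \Cref{thm:main} grows exponentially with the dimension.

\begin{Cor}\label{cor:gap}
Let $X$ be a variety of dimension $n\geq2$, and let
$$
0<\gamma<\gamma_n:=\kappa_n\frac{n^n}{(n+1)^{n+1}}.
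$$
If $q$ is large and $L$ is sufficiently ample, then the forms in $I(\sigma_qX)_{q+1}$ have a common zero outside $\sigma_{\lfloor\gamma q\rfloor}X$. Here $\gamma_n\geq(2/\sqrt3)^n/(11n(n+1))$.
\end{Cor}

The second concerns the Veronese variety $v_d(\PP^n)$, with $q$ allowed to grow with $d$. Let $q(n,d)$ be the largest $q$ such that $\sigma_qv_d(\PP^n)$ lies on a hypersurface of degree $q+1$.

\begin{Cor}\label{cor:Veronese}
For fixed $n\geq2$ and $d\to\infty$ we have
$$
\bigl(2^{-n}-o(1)\bigr)\binom{n+d}{n}\leq q(n,d)\leq\bigl(\kappa_n^{-1}+o(1)\bigr)\binom{n+d}{n}.
$$
\end{Cor}

The variety $\sigma_qv_d(\PP^n)$ is a proper subvariety whenever $(n+1)q<\binom{n+d}{n}$. So equations of degree $q+1$ exist only in an exponentially small part of that range. For $n=2$ the two bounds agree.

We do not settle \Cref{Q:Eisenbud} in dimensions three to six, and we make no attempt to optimize $q_0$. \Cref{Analogue} compares the argument with its combinatorial analogue.

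\begin{table}[h!]
\centering
\begin{tabular}{c|c}
secant complexes & secant varieties \\ \hline\hline
vertices & exponents in $n-1$ local coordinates \\ \hline
edges & relevant vectors \\ \hline
independent $(q+1)$-sets & leading terms of equations of degree $q+1$ \\ \hline
contracting an edge & letting two points collide
\end{tabular}
\caption{The combinatorial analogue}
\label{Analogue}
\end{table}

In \Cref{Sec:Prelim} we turn equations into symmetric polynomials. \Cref{Sec:Contract} bounds the degrees of these polynomials by contracting edges, and \Cref{Sec:special} supplies the lattices. \Cref{thm:main} is proved in \Cref{Sec:Main} and the two corollaries in \Cref{Sec:Numerical}. \Cref{Sec:Problems} lists what remains open.

\section{Preliminaries}\label{Sec:Prelim}

\begin{Notation}
\phantom{}
\begin{enumerate}
\item $\NN=\{0,1,2,\ldots\}$, and $|a|$ is the sum of the coordinates of $a\in\ZZ^b$. Thus $a\mapsto|a|$ is linear.
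\item $\widehat Y\subseteq V^\ast$ is the affine cone over $Y\subseteq\PP^r$.
\item A polynomial $F(p_1,\ldots,p_N)$ in points $p_i\in\CC^n$ is \emph{symmetric} if it is invariant under permutations of the points. Its degree is the total degree in all $nN$ coordinates.
\item For $N\geq2$ let $J_{n,N}$ be the space of symmetric polynomials that vanish when $p_1=p_2$. It is graded, and $\omega_n(N)$ is the least degree of a nonzero element.
\end{enumerate}
\end{Notation}

\subsection{Equations as symmetric polynomials}
For a form $f\in S_k$ let $\widetilde f\in V^{\otimes k}$ be its polarization. It is the symmetric multilinear form on $V^\ast$ with $\widetilde f(\varphi,\ldots,\varphi)=f(\varphi)$. If $f\in I(\sigma_qX)$, then $f(\lambda_1\varphi_1+\cdots+\lambda_q\varphi_q)=0$ for all $\varphi_i\in\widehat X$ and $\lambda_i\in\CC$. Expanding in the $\lambda_i$ gives the standard identity (cf.\ \cite{SidSul})
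\begin{equation}\label{eq:polar}
\widetilde f(\varphi_{i_1},\ldots,\varphi_{i_k})=0\quad\text{for all }i_1,\ldots,i_k\in\{1,\ldots,q\}.
\end{equation}

We test equations on the span of a fat point. The dimension count in part (1) below is the one that Iarrobino \cite{Iarrobino} used to produce nonsmoothable schemes.

\begin{Lem}\label{lem:test}
Let $H$ be very ample on $X$, let $1\leq n\leq\dim X$ and $m\geq1$, and suppose that $H^0(X,L\otimes H^{-m})\neq0$. Then there is a linear subspace $\Lambda\subseteq V^\ast$ with the following properties.
\begin{enumerate}
\item\label{Test1} If $(n+1)\ell<\binom{m+n}{n}$, then $\Lambda\not\subseteq\widehat{\sigma_\ell X}$.
\item\label{Test2} Suppose that $f\in I(\sigma_qX)_k$ does not vanish identically on $\Lambda$. Then there is a nonzero homogeneous symmetric polynomial in $k$ points of $\CC^n$, of degree at most $mk$, that vanishes whenever at most $q$ of the points are distinct.
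\end{enumerate}
\end{Lem}

\begin{proof}
Choose a nonzero section $\tau$ of $L\otimes H^{-m}$ and a smooth point $o\in X$ with $\tau(o)\neq0$. Choose sections $t_0,\ldots,t_{\dim X}$ of $H$ such that $t_0(o)\neq0$ and the functions $x_i=t_i/t_0$ are local coordinates centered at $o$. Let $Y$ be the analytic germ at $o$ given by $x_i=0$ for $i>n$. Trivializing $L$ by $\tau t_0^m$ and restricting to $Y$ gives a linear map
$$
\iota:V\to\CC\{x_1,\ldots,x_n\}.
$$
Let $\Lambda$ consist of the functionals $\psi\circ\iota$, where $\psi$ is a linear combination of Taylor coefficients of order at most $m$.

\eqref{Test1} Let $V'\subseteq V$ be spanned by the products of $\tau$ with the monomials of degree $m$ in $t_0,\ldots,t_n$. Then $\iota$ maps $V'$ isomorphically onto the polynomials of degree at most $m$. Hence the restriction $V^\ast\to V'^\ast$ maps $\Lambda$ onto a space of dimension $\binom{m+n}{n}$. It also maps $\widehat X$ into the cone over $v_m(\PP^n)$, which has dimension $n+1$. So it maps $\widehat{\sigma_\ell X}$ into a closed set of dimension at most $(n+1)\ell$.

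\eqref{Test2} Regard $F=\iota^{\otimes k}(\widetilde f)$ as a power series in $k$ points of $\CC^n$. It is symmetric. By \eqref{eq:polar} it vanishes on the locus where at most $q$ of the points are distinct. This locus is a union of linear subspaces, so each homogeneous component of $F$ has the same two properties. Finally, $f(\psi\circ\iota)=\psi^{\otimes k}(F)$ involves only terms of $F$ of degree at most $mk$. If it is nonzero, then so is some component of degree at most $mk$.
\end{proof}

\subsection{Secant complexes and Voronoi graphs}
The $q$-secant complex of the clique complex of a graph $G$ consists of the unions of $q$ cliques. In degree $q+1$ its Stanley--Reisner ideal is spanned by the independent $(q+1)$-sets of $G$; see \cite[Theorem 2.9]{CJ} and \cite[Theorem 3.2]{SS}. When these generate the ideal, no edge lies in a minimal nonface, and edge contraction preserves homology \cite[Corollary 2.14]{CJ}.

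We will not need these statements themselves. We need an analogue of the fact behind them, that the two ends of an edge never occur together in an equation of degree $q+1$. For Voronoi graphs it comes from the following lemma.

\begin{Lem}\label{lem:Voronoi}
Let $Q$ be a positive definite quadratic form on $\ZZ^b$, and let $\mu$ be its minimum on nonzero vectors.
\begin{enumerate}
\item\label{Vor1} Let $a,a'$ be equal or adjacent in $G_Q$. If $c+c'=a+a'$ and $(c,c')$ is neither $(a,a')$ nor $(a',a)$, then $Q(c)+Q(c')>Q(a)+Q(a')$.
\item\label{Vor2} If $0<Q(v)<2\mu$, then $v$ is relevant.
\end{enumerate}
\end{Lem}

\begin{proof}
\eqref{Vor1} We have $2Q(c)+2Q(c')=Q(c+c')+Q(c-c')$. The vector $c-c'$ is congruent to $a-a'$ modulo $2\ZZ^b$ and differs from $\pm(a-a')$. Hence $Q(c-c')>Q(a-a')$.

\eqref{Vor2} Let $w=v-2u$ with $w\neq\pm v$. Then $u$ and $v-u$ are nonzero, so
$$
Q(w)+Q(v)=2Q(u)+2Q(v-u)\geq4\mu>2Q(v).\qedhere
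$$
\end{proof}

\section{Contracting edges of Voronoi graphs}\label{Sec:Contract}

Fix $n\geq2$, put $b=n-1$, and fix a positive definite form $Q$ on $\ZZ^b$. Write a point of $\CC^n$ as $p=(u,z)$ with $u\in\CC^b$ and $z\in\CC$. A polynomial in $N$ points has a unique expansion
$$
F=\sum_{\mathbf a=(a_1,\ldots,a_N)\in(\NN^b)^N}F_{\mathbf a}(z_1,\ldots,z_N)\,u_1^{a_1}\cdots u_N^{a_N}.
$$
We call $\mathbf a$ a \emph{leading exponent} of $F\neq0$ if it maximizes $\sum_iQ(a_i)$ subject to $F_{\mathbf a}\neq0$. Put $K(0)=2$, $K(v)=1$ for relevant $v$, and $K(v)=0$ for all other $v$.

If there were no coordinate $z$, the next statement would say that a leading exponent is an independent set of $G_Q$. Related divisibility arguments appear in Feigin and Stoyanovsky \cite{FS} and, for $n=2$, in Cavey \cite{Cavey}.

\begin{Prop}\label{prop:contract}
If $\mathbf a$ is a leading exponent of $0\neq F\in J_{n,N}$, then $F_{\mathbf a}$ is divisible by
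$$
\prod_{i<j}(z_i-z_j)^{K(a_i-a_j)}.
$$
\end{Prop}

\begin{proof}
The linear forms $z_i-z_j$ are pairwise coprime, so we may treat one pair $i<j$ with $a_i,a_j$ equal or adjacent. Write $\mathbf a[c,c']$ for the tuple obtained from $\mathbf a$ by replacing $(a_i,a_j)$ with $(c,c')$.

We contract the pair by setting $p_j=p_i$, which annihilates $F$. Taking the coefficient of $u_i^{a_i+a_j}\prod_{l\neq i,j}u_l^{a_l}$ gives
\begin{equation}\label{eq:contract}
\sum_{c+c'=a_i+a_j}F_{\mathbf a[c,c']}\big|_{z_j=z_i}=0.
\end{equation}
By \Cref{lem:Voronoi}\eqref{Vor1} and the maximality of $\mathbf a$, we have $F_{\mathbf a[c,c']}=0$ unless $(c,c')$ is $(a_i,a_j)$ or $(a_j,a_i)$. Since $F$ is symmetric, $F_{\mathbf a[a_j,a_i]}$ is obtained from $F_{\mathbf a}$ by exchanging $z_i$ and $z_j$. The two therefore agree on $z_i=z_j$, and \eqref{eq:contract} shows that $z_i-z_j$ divides $F_{\mathbf a}$.

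If $a_i=a_j$, then $F_{\mathbf a}$ is symmetric in $z_i,z_j$. The quotient $F_{\mathbf a}/(z_i-z_j)$ is then antisymmetric, so it is divisible by $z_i-z_j$ once more.
\end{proof}

Thus a leading exponent must pay in degree, either for lying far from the origin or for spanning many edges. The following is the main result of this section.

\begin{Thm}\label{thm:order}
Let $P$ be an admissible function on $\ZZ^{n-1}$ of mass $\kappa$. There is an integer $C\geq0$, depending only on $P$, such that for all integers $N\geq2$ and $M\geq1$,
$$
\omega_n(N)\geq(M-1)N-\frac1\kappa\binom{M+C}{n+1}.
$$
\end{Thm}

\begin{proof}
For finitely supported real functions $g,h$ on $\ZZ^b$ put
$$
B(g,h)=\sum_{a,a'}P(a-a')g(a)h(a').
$$
The Fourier transform of $P$ is nonnegative, so $B$ is positive semidefinite by Parseval's identity.

Let $0\neq F\in J_{n,N}$ be homogeneous, and let $\mathbf a$ be a leading exponent with respect to a form $Q$ for which $P$ is admissible. Let $\rho(a)$ be the number of indices $i$ with $a_i=a$. Since $P\leq K$ and $P(0)\leq2$, \Cref{prop:contract} gives
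\begin{equation}\label{eq:energy}
\deg F\geq\sum_i|a_i|+\sum_{i<j}P(a_i-a_j)\geq\sum_i|a_i|+\frac12B(\rho,\rho)-N.
\end{equation}

We bound $B(\rho,\rho)$ with a test function. Choose an integer $R$ that bounds the absolute values of the coordinates of all vectors in the support of $P$. Put $g(a)=\max\{M-|a|,0\}$ if every coordinate of $a$ is at least $-R$, and $g(a)=0$ otherwise. Since $P$ is even and nonnegative, every $a\in\NN^b$ satisfies
$$
\sum_vP(v)g(a+v)\geq\sum_vP(v)\bigl(M-|a|-|v|\bigr)=\kappa(M-|a|).
$$
Therefore
\begin{equation}\label{eq:mixed}
B(\rho,g)\geq\kappa\Bigl(MN-\sum_i|a_i|\Bigr).
\end{equation}

Next, $2g(a)g(a')\leq g(a)^2+g(a')^2$ gives $B(g,g)\leq\kappa\sum_ag(a)^2$. Put $M'=M+bR$. Translating by $(R,\ldots,R)$ and using $x^2\leq2\binom{x+1}{2}$, we obtain
$$
\sum_ag(a)^2\leq2\sum_{a\in\NN^b,\ |a|<M'}\binom{M'-|a|+1}{2}=2\binom{M'+b+1}{b+2}.
$$
The last equality holds because the sum counts the monomials of degree $M'-1$ in $b+3$ variables. With $C=bR+n$ this reads
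\begin{equation}\label{eq:self}
B(g,g)\leq2\kappa\binom{M+C}{n+1}.
\end{equation}

Finally, $B(\rho-g/\kappa,\rho-g/\kappa)\geq0$. Together with \eqref{eq:mixed} and \eqref{eq:self} this yields
$$
\frac12B(\rho,\rho)\geq\frac{B(\rho,g)}{\kappa}-\frac{B(g,g)}{2\kappa^2}\geq MN-\sum_i|a_i|-\frac1\kappa\binom{M+C}{n+1}.
$$
Substituting into \eqref{eq:energy} completes the proof.
\end{proof}

Further contractions extend the bound to equations of degree above $q+1$.

\begin{Lem}\label{lem:higher}
Let $q<k\leq2q$. Let $F\neq0$ be a homogeneous symmetric polynomial in $k$ points of $\CC^n$ that vanishes whenever at most $q$ of the points are distinct. Then $\deg F\geq\omega_n(N)$ for some $N\geq2q-k+2$.
\end{Lem}

\begin{proof}
For $0\leq i\leq k-q$ let $F^{(i)}$ be obtained from $F$ by setting
$$
p_2=p_1,\quad p_4=p_3,\quad\ldots,\quad p_{2i}=p_{2i-1}.
$$
This makes sense because $2(k-q)\leq k$. We have $F^{(0)}\neq0$ and $F^{(k-q)}=0$. Choose $i<k-q$ with $F^{(i)}\neq0$ and $F^{(i+1)}=0$, and put $N=k-2i\geq2q-k+2$.

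The polynomial $F^{(i)}$ is symmetric in its last $N$ points and vanishes when two of them coincide. Expand it in the coordinates of $p_1,p_3,\ldots,p_{2i-1}$. Any nonzero coefficient is an element of $J_{n,N}$ of degree at most $\deg F$.
\end{proof}

\section{Special families of lattices}\label{Sec:special}

In this section we construct admissible functions of large mass. The first source is cliques.

\begin{Lem}\label{lem:clique}
If $G_Q$ has a clique $\Gamma$ with $s$ vertices, then $Q$ has an admissible function of mass $2s$.
\end{Lem}

\begin{proof}
Put
$$
P(v)=\frac2s\,\#\{(a,a')\in\Gamma^2:a-a'=v\}.
$$
This function is even, has mass $2s$ and satisfies $P(0)=2$. It is supported on $0$ and relevant vectors, and its Fourier transform is $\frac2s\bigl|\sum_{a\in\Gamma}e^{\sqrt{-1}\langle a,\theta\rangle}\bigr|^2\geq0$.

It remains to check that $P(v)\leq1$ for $v\neq0$, and we may assume $s\geq2$. Suppose that $a-a'=c-c'\neq0$ with $a,a',c,c'\in\Gamma$. Then $a+c'=a'+c$. Applying \Cref{lem:Voronoi}\eqref{Vor1} to both pairs shows that they coincide up to order, so $a=c$ and $a'=c'$. Hence $P(v)\leq2/s\leq1$.
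\end{proof}

Large cliques are found by a deletion argument modeled on the construction of acute sets by Erd\H{o}s and F\"uredi \cite{EF}.

\begin{Prop}\label{prop:random}
For every $b\geq1$ some Voronoi graph on $\ZZ^b$ has a clique with at least $(2/\sqrt3)^b/(4\sqrt2\,b)$ vertices.
\end{Prop}

\begin{proof}
Put $x=\sqrt{2\cdot3^b}$, and choose a prime $\ell$ with $x<\ell\leq2x$. Choose $h\in\{0,\ldots,\ell-1\}^b$ and $t\in\ZZ/\ell$ uniformly and independently, and set
$$
\Gamma_0=\{a\in\{0,1\}^b:\langle h,a\rangle\equiv t\bmod\ell\}.
$$
Call an ordered triple $(a,a',c)$ of distinct points of $\{0,1\}^b$ \emph{thin} if $c_i=a_i$ whenever $a_i=a_i'$. There are at most $6^b$ thin triples. Three distinct points of $\{0,1\}^b$ are affinely independent over every field, so a given triple lies in $\Gamma_0$ with probability $\ell^{-3}$.

Delete from $\Gamma_0$ the first entry of each thin triple in $\Gamma_0$, and call the result $\Gamma_1$. For some choice of $h$ and $t$,
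$$
|\Gamma_1|\geq\frac{2^b}{\ell}-\frac{6^b}{\ell^3}\geq\frac{2^{b-1}}{\ell}\geq\frac{(2/\sqrt3)^b}{4\sqrt2}.
$$
The integer $\langle h,a\rangle$ takes at most $b$ values on $\Gamma_1$. So it is constant on a subset $\Gamma$ with $|\Gamma|\geq|\Gamma_1|/b$.

We claim that $\Gamma$ is a clique for $Q(w)=\sum_iw_i^2+\langle h,w\rangle^2$. Let $a\neq a'$ lie in $\Gamma$, put $v=a-a'$, and let $w\in v+2\ZZ^b$. Then
$$
Q(w)\geq\sum_iw_i^2\geq\sum_iv_i^2=Q(v).
$$
Suppose that equality holds. Then $\langle h,w\rangle=0$, and $w$ is obtained from $v$ by changing signs of coordinates. So $c=(w+a+a')/2$ lies in $\{0,1\}^b$, agrees with $a$ wherever $a$ and $a'$ agree, and satisfies $\langle h,c\rangle=\langle h,a\rangle$. In particular $c\in\Gamma_0$. As $a$ was not deleted, $c$ is $a$ or $a'$, that is, $w=\pm v$.
\end{proof}

In rank six we use the root system $\Phi$ of type $E_8$, normalized so that its $240$ roots have squared length $2$. We need the following theorem of Serre.

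\begin{Thm}[\cite{Serre}; see also \cite{DMMV}]\label{thm:Serre}
Every element $g$ of the compact Lie group of type $E_8$ satisfies $\tr\Ad(g)\geq-8$. Equivalently,
$$
16+\sum_{\alpha\in\Phi}\cos\langle\alpha,\theta\rangle\geq0\quad\text{for all }\theta\in\RR^8.
$$
\end{Thm}

Dutour Sikiri\'c, Madore, Moustrou and Vallentin \cite{DMMV} used this inequality in their spectral bound for chromatic numbers of Voronoi graphs. We project it to the lattice $E_6^\ast$.

\begin{Prop}\label{prop:E6}
There is an admissible function on $\ZZ^6$ of mass $256/11$.
\end{Prop}

\begin{proof}
Fix a root sublattice $A_2$ of the even lattice $E_8$. Let $\pi$ be the orthogonal projection onto $A_2^\perp\cong\RR^6$. Then $\pi(E_8)$ is a lattice of rank six. We identify it with $\ZZ^6$ and take $Q$ to be the squared length.

Every $x\in E_8$ has the form $x=x'+\pi(x)$, where $x'$ lies in the dual lattice $A_2^\ast$. The three cosets of $A_2$ in $A_2^\ast$ have minimal squared lengths $0$, $2/3$ and $2/3$. Each of the two nontrivial cosets has exactly three minimal vectors, and every other nonzero vector of $A_2^\ast$ has squared length greater than $2/3$.

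Adding an element of $A_2$ to $x$, we can arrange $\|x'\|^2\leq2/3$ without changing $\pi(x)$. Since $E_8$ is even, this has two consequences. First, $Q(v)\geq4/3$ for all nonzero $v\in\pi(E_8)$. Second, $E_8\cap\ker\pi=A_2$.

So exactly six roots map to $0$. Suppose that a root $\alpha$ maps to $v\neq0$. Then $Q(v)\leq2<8/3$, and $v$ is relevant by \Cref{lem:Voronoi}\eqref{Vor2}. Moreover $\alpha-v$ lies in a coset of $A_2$ determined by $v$ and has squared length at most $2/3$. Hence at most three roots map to $v$.

Now put
$$
P(0)=\frac{16+6}{11}=2,\qquad P(v)=\frac1{11}\,\#\{\alpha\in\Phi:\pi(\alpha)=v\}\quad\text{for }v\neq0.
$$
Then $P$ is even, $P(v)\leq3/11$ for $v\neq0$, and the mass is $(16+240)/11$. The Fourier transform of $11P$ is the restriction to $A_2^\perp$ of the function in \Cref{thm:Serre}, so it is nonnegative.
\end{proof}

\begin{proof}[Proof of \Cref{thm:kappa}]
The form $Q(w)=\sum_iw_i^2+|w|^2$ on $\ZZ^{n-1}$ takes even values, so its minimum is $2$. By \Cref{lem:Voronoi}\eqref{Vor2} the origin and the standard basis vectors form a clique with $n$ vertices. Thus $\kappa_n\geq2n$ by \Cref{lem:clique}. The same lemma and \Cref{prop:random} give
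$$
\kappa_n\geq\frac{(2/\sqrt3)^{n-1}}{2\sqrt2\,(n-1)}\geq\frac1{4n}\left(\frac2{\sqrt3}\right)^n.
$$
The last assertion is \Cref{prop:E6}.
\end{proof}

\section{Property $N_{q+1,p}$ of $q$-secant varieties}\label{Sec:Main}

We now show that the space $\Lambda$ of \Cref{lem:test} is too large to lie in $\widehat{\sigma_qX}$, while no equation of low degree detects this.

\begin{proof}[Proof of \Cref{thm:main}]
Apply \Cref{lem:test} with $n=7$. Since $8q<\binom{m+7}{7}$, there is a point $\varphi\in\Lambda$ outside $\widehat{\sigma_qX}$. We claim that $f(\varphi)=0$ for every $f\in I(\sigma_qX)_k$ with $k\leq\frac{126}{125}q$, provided that $q$ exceeds an absolute constant.

Suppose that $f(\varphi)\neq0$. By \Cref{lem:test}\eqref{Test2} there is a nonzero homogeneous symmetric polynomial $F$ in $k$ points of $\CC^7$ that vanishes whenever at most $q$ of them are distinct, and
\begin{equation}\label{eq:upper}
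\deg F\leq mk\leq\frac{126}{125}\,mq.
\end{equation}
Since $F\neq0$, we have $k>q$. By \Cref{lem:higher}, $\deg F\geq\omega_7(N)$ for some $N\geq\frac{124}{125}q$.

We apply \Cref{thm:order} to the function of \Cref{prop:E6}, with $M=\lceil8m/7\rceil$. In what follows $o(1)$ denotes a quantity that depends only on $q$ and tends to $0$ as $q\to\infty$. The minimality of $m$ gives $q=(1+o(1))m^7/8!$, and hence
$$
\binom{M+C}{8}=(1+o(1))\left(\frac87\right)^8\frac{m^8}{8!}=(1+o(1))\left(\frac87\right)^8mq.
$$
It follows that
\begin{equation}\label{eq:lower}
\deg F\geq\left(\frac87\cdot\frac{124}{125}-\frac{11}{256}\left(\frac87\right)^8-o(1)\right)mq.
\end{equation}
Now
$$
\frac87\cdot\frac{124}{125}-\frac{126}{125}=\frac{22}{175}>0.1257,
\qquad
\frac{11}{256}\left(\frac87\right)^8=\frac{720896}{5764801}<0.1251.
$$
So \eqref{eq:lower} contradicts \eqref{eq:upper} once $q\geq q_0$, where $q_0$ does not depend on $X$, $H$ or $L$. This proves \eqref{Main1}.

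We may take $q_0\geq125$, so that $q+1\leq1.008\,q$. Then the forms of degree $q+1$ do not generate $I(\sigma_qX)$, which proves \eqref{Main2}.
\end{proof}

\begin{Rmk}
For the forms of degree $q+1$, the argument works in dimension $n$ as soon as $\kappa_n>(n+1)^{n+1}/n^n$; this is \Cref{cor:gap} with $\gamma=1$. For $n=7$ the threshold is about $20.37$, while $256/11$ is about $23.27$. The bound $\kappa_n\geq2n$, which comes from the standard triangulation of $\ZZ^{n-1}$, never reaches the threshold. So the choice of lattice is essential.
\end{Rmk}

\section{Numerical consequences}\label{Sec:Numerical}

\begin{proof}[Proof of \Cref{cor:gap}]
Choose an admissible function on $\ZZ^{n-1}$ whose mass $\kappa$ satisfies $\gamma<\kappa n^n/(n+1)^{n+1}$. Let $m$ be the least integer with $\binom{m+n}{n}>(n+1)\gamma q$, so that
$$
\frac{m^{n+1}}{(n+1)!}=(1+o(1))\,\gamma mq\quad\text{as }q\to\infty.
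$$
Fix a very ample $H$. For sufficiently ample $L$ we have $H^0(X,L\otimes H^{-m})\neq0$, so \Cref{lem:test} gives a space $\Lambda$ that is not contained in the cone over $\sigma_{\lfloor\gamma q\rfloor}X$.

If some form in $I(\sigma_qX)_{q+1}$ did not vanish on $\Lambda$, then $\omega_n(q+1)\leq m(q+1)$ by \Cref{lem:test}\eqref{Test2}. But \Cref{thm:order} with $M=\lceil(n+1)m/n\rceil$ gives
$$
\omega_n(q+1)\geq\left(1+\frac1n-\frac\gamma\kappa\left(\frac{n+1}{n}\right)^{n+1}-o(1)\right)mq.
$$
By the choice of $\kappa$, the expression in parentheses tends to a limit greater than $1$. This is a contradiction for large $q$.

The estimate for $\gamma_n$ follows from \Cref{thm:kappa} and the inequality $4(1+1/n)^n<11$.
\end{proof}

\begin{proof}[Proof of \Cref{cor:Veronese}]
If $q+1\leq\binom{n+\lfloor d/2\rfloor}{n}$, then the middle catalecticant matrix has nonzero minors of size $q+1$, and they vanish on $\sigma_qv_d(\PP^n)$. This gives the lower bound.

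For the upper bound put $N=q+1$, and let $0\neq f\in I(\sigma_qv_d(\PP^n))_N$. The ideal is stable under the diagonal torus, so we may assume that $f$ is a weight vector, of weight $(w_0,\ldots,w_n)$ with $\sum_iw_i=dN$. After permuting the coordinates we have $w_0\geq dN/(n+1)$.

Regard $\widetilde f$ as a polynomial of degree $d$ in each of $N$ points of $\CC^{n+1}$, and set the $0$-th coordinate of each point equal to $1$. By \eqref{eq:polar} the result is a nonzero element of $J_{n,N}$. Its degree is $dN-w_0\leq ndN/(n+1)$.

Take an admissible function of mass $\kappa$, and apply \Cref{thm:order} with $M=d+1$. We obtain
$$
\frac{ndN}{n+1}\geq dN-\frac1\kappa\binom{d+1+C}{n+1},
$$
that is,
$$
N\leq\frac{n+1}{\kappa d}\binom{d+1+C}{n+1}=\bigl(\kappa^{-1}+o(1)\bigr)\binom{n+d}{n}.
$$
Since $\kappa$ can be taken arbitrarily close to $\kappa_n$, the proof is complete.
\end{proof}

\section{Problems}\label{Sec:Problems}

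By \cite{CLPS} and \Cref{thm:main}, \Cref{Q:Eisenbud} has an affirmative answer for all $q$ when $\dim X\leq2$, and a negative answer for all large $q$ when $\dim X\geq7$.

\begin{Q}
What is the answer for smooth varieties of dimension $3$, $4$, $5$ or $6$?
\end{Q}

In dimension three a negative answer cannot be set-theoretic. Finite Gorenstein subschemes of a smooth threefold are smoothable, so minors of size $q+1$ cut out $\sigma_qX$ as a set when $L$ is sufficiently ample; see \cite{BB} and \cite{BBF}.

The next problem asks how far the present method is from the truth. Squares of alternating polynomials lie in $J_{n,N}$. Together with \Cref{thm:order} they show that, as $N\to\infty$,
$$
\kappa_n^{1/n}-o(1)\leq\frac{\omega_n(N)}{\frac{n}{n+1}(n!)^{1/n}N^{1+1/n}}\leq2+o(1).
$$

\begin{Prob}
Decide whether this ratio tends to $2$. It does for $n=2$. Since $2^4>5^5/4^4$, an affirmative answer for $n=4$ would show by the argument of \Cref{Sec:Main} that property $N_{q+1,1}$ fails for large $q$ in every dimension at least four.
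\end{Prob}

\begin{Prob}
Find the least $q$ for which \Cref{Q:Eisenbud} has a negative answer for some smooth variety. By \cite{CLPS} it is at least $4$.
\end{Prob}

\end{document}
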